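\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\ep}{\varepsilon}
\newcommand{\son}{\Gamma_{\rm son}}
\newcommand{\n}{\mathbf n}
\newcommand{\av}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}
\title[Regular shock reflection with vorticity]
{Transonic Shocks for 2-D Self-Similar Euler Flows with Vorticity: Regular Reflection by Large-Angle Wedges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the existence of global regular shock reflection configurations for the two-dimensional isentropic Euler equations, without assuming that the flow is potential. The incident shock has arbitrary strength, the adiabatic exponent satisfies $1\le\gamma\le2$, and the wedge angle is close to $\pi/2$. Mathematically, this is a free boundary problem for a composite hyperbolic-elliptic system. Its elliptic part degenerates on a sonic arc and its hyperbolic part degenerates near the vertex of the wedge, where the specific vorticity is unbounded. The key estimate shows that the velocity is nevertheless bounded and the flow remains pseudo-subsonic. The solution converges to the normal reflection as the angle tends to $\pi/2$, and the first-order correction of the density is given by Lighthill's linear theory.
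\end{abstract}
\maketitle

\section{Introduction}
This paper studies the transonic shock which appears when a plane shock hits a wedge head-on. The gas obeys the isentropic Euler equations
\begin{equation}\label{euler}
\partial_t\rho+\dv(\rho u)=0,\qquad \partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=0,\qquad p=\rho^\gamma/\gamma,
\end{equation}
where $\rho$, $u$, $p$ are the density, velocity and pressure at the point $z\in\mathbb R^2$. The sound speed is $c=\rho^{(\gamma-1)/2}$. For a flow depending only on $\xi=z/t$, the pseudo-velocity $v=u-\xi$ satisfies
\begin{equation}\label{ss}
\dv(\rho v)+2\rho=0,\qquad \dv(\rho v\otimes v)+\nabla p+3\rho v=0 .
\end{equation}
The flow is pseudo-subsonic if $q:=|v|<c$. In the regular reflection described by von Neumann \cite{vN} and Courant--Friedrichs \cite{CR}, the reflected shock is straight near the reflection point. It then bends and becomes transonic. The problem is to show that \eqref{ss} has a global solution of this form. We solve it for large-angle wedges and $1\le\gamma\le2$ (Theorem \ref{main}).

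Our starting point is the work of Fang--Gao--Xiang--Zhao \cite{FGXZ} on transonic shocks in a nozzle under large gravity. There, zero-order terms which are not small couple the elliptic and hyperbolic parts of the steady Euler system, and an integral solvability condition determines the shock front. System \eqref{ss} has both features. However, \cite{FGXZ} and the related nozzle theory \cite{CY,FX,LXY} need a flow which is uniformly subsonic behind the shock and has no stagnation point. Both properties fail in shock reflection.

The stagnation point is the main difficulty. The curved shock creates vorticity $\omega$, and $X=\omega/\rho$ solves $v\cdot\nabla X=X$. The streamlines accumulate near the vertex, so $X$ grows without bound, and the natural space for $\omega$ is $L^{2,\infty}$. This space just fails to bound the velocity. Even a small vorticity could therefore produce supersonic regions or cavities, in which elliptic estimates are lost. We exclude them by an induction on scales. At a scale where the mean of $v$ is small, there is nothing to prove. At the first scale where it is not small, the flow sweeps the vorticity through the ball, and the scale-invariant norms decay at all smaller scales. A maximum principle for the Bernoulli function makes this estimate relative to the local sound speed, for which no positive lower bound is available.

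Away from the vertex we solve a degenerate elliptic equation for the enthalpy and recover the velocity by transport. The ellipticity near the sonic arc then follows from a one-dimensional barrier. The two constructions overlap in an annulus and are matched by a single fixed point argument.

There is a large literature on this problem for simplified models. For potential flow, Chen--Feldman proved existence for large-angle wedges in \cite{CF1} and up to the detachment angle in \cite{CF2}; see also Elling--Liu \cite{EL} for flow onto a wedge. The nonlinear wave system and the pressure gradient system were treated in \cite{CKK,CDX,Zh}. For the Euler equations, the linearized problem was studied by Lighthill \cite{Li} and S.~Chen \cite{Ch}. Serre \cite{Se} derived a priori properties of solutions, including a maximum principle for the pressure and the vortical singularity. Chen--Feldman--Xiang \cite{CFX} proved, under structural assumptions on a solution, that its velocity is not in $H^1$. As far as we know, the existence of a regular reflection with a curved shock has remained open for \eqref{euler}. Self-similar incompressible flows with large homogeneous data were recently constructed in \cite{Choi,HQSZ}; in that setting there is no Mach number to control.

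Several of our tools come from these works. The oblique derivative condition for the pressure goes back to \cite{Li}. The one-point condition at the foot of the shock is used in \cite{CKK,CDX,Zh}. The splitting into a pressure equation and transport equations is in the spirit of \cite{CY}. The parabolic scaling and the almost tangential boundary condition near the sonic arc are from \cite{CF1}.

Section 2 formulates the problem and states the main theorem. Section 3 reformulates the equations behind the shock front. Section 4 solves the enthalpy problem away from the vertex, and Section 5 treats the flow near the vertex. Section 6 sets up the iteration and proves Theorem \ref{main}.

\section{Free boundary problem and main theorem}
\subsection{Shock relations and constant states}
Let the half-angle of the wedge be $\pi/2-\ep$. By symmetry we work in
\[
\mathcal D=\{\xi_2>0,\ \xi_1<\xi_2\tan\ep\},
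\]
with the slip condition $u\cdot\n=0$ on the walls $\Gamma_0=\partial\mathcal D\cap\{\xi_2=0\}$ and $\Gamma_1=\partial\mathcal D\cap\{\xi_1=\xi_2\tan\ep\}$. At $t=0$ the gas is in state (0), $(\rho_0,0)$, for $z_1>0$, and in state (1), $(\rho_1,u_1)$, for $z_1<0$. Here
\[
\rho_1>\rho_0>0,\qquad u_1=(j,0),\qquad j=\big((p(\rho_1)-p(\rho_0))(\rho_0^{-1}-\rho_1^{-1})\big)^{1/2}.
\]
The incident shock is $\xi_1=\sigma_0:=\rho_1j/(\rho_1-\rho_0)$. We write $h=(\rho^{\gamma-1}-1)/(\gamma-1)$ for the enthalpy, with $h=\ln\rho$ if $\gamma=1$. Thus $c^2=1+(\gamma-1)h$.

Consider a shock with state (1) ahead of it and unit normal $\nu$ pointing downstream. Let $w=(u_1-\xi)\cdot\nu$. The entropy condition is $w>c(\rho_1)$, and the Rankine--Hugoniot conditions are
\begin{equation}\label{RH}
u=u_1-J(w)\nu,\qquad h=h_s(w),
\end{equation}
where $J>0$ and $\rho>\rho_1$ are determined by $\rho_1w=\rho(w-J)$ and $\rho_1wJ=p(\rho)-p(\rho_1)$. Put $v_\nu=w-J$ and $M_\nu=v_\nu/c<1$. Differentiating these relations, and using the convexity of $p$, we get
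\begin{equation}\label{RHd}
h_s'=\frac{2Jv_\nu}{w(1-M_\nu^2)},\qquad J'=\frac{1+M_\nu^2}{2v_\nu}h_s',\qquad wv_\nu=\frac{p(\rho)-p(\rho_1)}{\rho-\rho_1}\le c^2 .
\end{equation}
The normal reflection corresponds to the unique $\bar w$ with $J(\bar w)=j$.

\begin{lem}\label{state2}
For small $\ep>0$ there is a straight shock $\xi_1=f_0(\xi_2)$ through $P_0=(\sigma_0,\sigma_0\cot\ep)$ which joins state (1) to a constant state (2), $(\rho_2,u_2)$, with $u_2$ parallel to $\Gamma_1$. It tends smoothly to the normal reflection as $\ep\to0$. Moreover $u_2=O(\ep)$ and $f_0'=k_0\ep+O(\ep^2)$ with $k_0>1$.
\end{lem}
\begin{proof}
For $\nu=(\cos k\ep,-\sin k\ep)$ the slip condition reads
\[
J\big((j-\sigma_0)\cos k\ep+\sigma_0\cot\ep\sin k\ep\big)\cos((k-1)\ep)=j\cos\ep .
\]
At $\ep=0$ its root is $k_0=1+(\bar w-j)/\sigma_0$. Since $J'>0$, the implicit function theorem applies.
\end{proof}

Using the scaling invariance of \eqref{ss}, we normalize $\rho_2=1$. The other constants then depend smoothly on $\ep$. At $\ep=0$ the reflected shock is $\xi_1=-M$, with $0<M<1$. Let $P_1=(f_0(\ell),\ell)$ be the upper intersection of the straight shock with the sonic circle $|\xi-u_2|=1$. Let $\son$ be the arc of this circle from $P_1$ to $\Gamma_1$.

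\subsection{Transonic shock solution}
The curved shock front is $\Gamma_f=\{\xi_1=f(\xi_2),\ 0<\xi_2<\ell\}$, where
\begin{equation}\label{ends}
f(\ell)=f_0(\ell),\qquad f'(\ell)=f_0',\qquad f'(0)=0 .
\end{equation}
Its foot is $P_2=(f(0),0)$. Let $\Omega$ be the domain bounded by $\Gamma_f$, $\son$ and the walls.

\begin{defn}[Transonic shock solution]\label{def}
A triple $(\rho,u;f)$, with $f\in C^2[0,\ell]$ satisfying \eqref{ends} and $(\rho,u)\in L^\infty\cap W^{1,1}(\Omega)$, is a transonic shock solution if:
\begin{enumerate}
\item \eqref{ss} holds in $\Omega$, and $\rho>0$, $q<c$ almost everywhere;
\item $u\cdot\n=0$ on the walls, and $(\rho,u)=(1,u_2)$ on $\son$;
\item $w>c(\rho_1)$ and \eqref{RH} hold on $\Gamma_f$.
\end{enumerate}
\end{defn}

Extend such a solution by state (2) between $\son$, $\Gamma_1$ and the segment $P_0P_1$, by state (0) for $\xi_1>\sigma_0$, and by state (1) elsewhere. The result is a global self-similar weak solution of the initial-boundary value problem for \eqref{euler}. Its only jumps are the incident and reflected shocks, and both are compressive.

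\subsection{Main theorem}
\begin{thm}\label{main}
Let $1\le\gamma\le2$, and let the incident shock have any strength $\rho_1/\rho_0>1$. For each sufficiently small $R>0$ there are $\ep_0,C>0$ such that, for $0<\ep<\ep_0$, there is a solution in the sense of Definition \ref{def} with the following properties.
\begin{enumerate}
\item $f\in C^{2,1/4}[0,\ell]$, and $(\rho,u)\in W^{1,p}(\Omega)$ for all $p<2$. Outside $B_R(0)$, $(\rho,u)$ is Lipschitz up to $\partial\Omega$.
\item With $\omega=\curl u$,
\begin{gather*}
\|u\|_{L^\infty(\Omega)}+\|f''\|_{C^{1/4}}\le C\ep^{1/4},\\
\|\omega\|_{L^{2,\infty}(\Omega)}\le C\ep^{1/2},\qquad \|\rho-1\|_{L^2(\Omega)}\le C\ep .
\end{gather*}
\item The specific vorticity $\omega/\rho$ is not in $L^\infty(\Omega)$.
\item As $\ep\to0$, $(1-\rho)/\ep$ converges in $L^2_{\rm loc}$ to the solution $\bar Q$ of Lighthill's linear problem, defined in Section \ref{linear}.
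\end{enumerate}
\end{thm}

\begin{rem}
The restriction $\gamma\le2$ enters through the inequality $\rho\le2c^2$ in Section 5. We do not prove uniqueness, or a positive lower bound for the density near the vertex. Non-isentropic flows and wedge angles far from $\pi/2$ are not covered.
\end{rem}

\begin{rem}[Notation]
We put $\alpha=1/4$, $\eta=\ep^{13/24}$ and $(a_1,a_2)^\perp=(-a_2,a_1)$. Note that $\eta^2=o(\ep)$. The polar frame at the origin is $(e_r,e_\vartheta)$, the components of $u$ in it are $(u^r,u^\vartheta)$, and $S_r=\overline{\mathcal D}\cap\{|\xi|=r\}$. Near the origin, functions on $\mathcal D$ are identified with functions on the quadrant $\{\xi_1<0<\xi_2\}$ by rescaling $\vartheta$. We also use $x=1-|\xi-u_2|$ and the polar angle $y$ about $u_2$.

The constants are chosen in this order: $\mu$ (Lemma \ref{divcurl}), $R\le\min\{\mu/10,M/4\}$, $C_0$ and $\Lambda$ (Section 6), $N$ (Theorem \ref{outer}), and finally $\ep$, which is always assumed small. Constants $C$ and terms $o(1)$ are uniform in the iterates and in the truncation level $L$ of Section 5, and $C$ is independent of $\ep$. Constants $\bar C$ are also independent of $N$ and $\Lambda$.
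\end{rem}

\section{Reformulation of the problem behind the shock front}
Let $A=I-c^{-2}v\otimes v$, $B=h+q^2/2$ and $X=\omega/\rho$. For a regular flow, \eqref{ss} is equivalent to
\begin{equation}\label{nc}
\dv u+c^{-2}v\cdot\nabla h=0,\qquad (v\cdot\nabla)u+\nabla h=0,
\end{equation}
and it implies
\begin{equation}\label{crocco}
A:\nabla u=0,\qquad \nabla B=-v-\omega v^\perp,\qquad v\cdot\nabla X=X .
\end{equation}
Near the vertex we use \eqref{crocco}. In the outer domain $\Omega_f=\Omega\cap\{|\xi|>R/2\}$ we regard $u,h,X$ as independent unknowns and use
\begin{gather}
(v\cdot\nabla)u=-\nabla h,\qquad v\cdot\nabla X=X,\label{tr}\\
\mathcal N(h):=A:\nabla^2h+b\cdot\nabla h+\nabla h\cdot H\nabla h=0,\label{heq}
\end{gather}
where
\[
b=\frac{2v}{c^2}+\frac{2\rho Xv^\perp}{q^2},\qquad H=\frac I{c^2}+\frac{\gamma\,v\otimes v}{c^4}+\frac{2A}{q^2}.
\]

On $\Gamma_f$ let $\nu=(1,-f')/(1+f'^2)^{1/2}$, $\tau=\nu^\perp$, $\kappa=f''/(1+f'^2)^{3/2}$ and $s=(\xi-u_1)\cdot\tau$. Then $\partial_\tau\nu=-\kappa\tau$ and $\partial_\tau w=\kappa s$. Define
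\[
d_\nu=\frac{v_\nu J-s^2(J'+v_\nu h_s'/c^2)}{1-M_\nu^2},\qquad d=d_\nu\nu+sh_s'\tau,\qquad \beta=-d^\perp=sh_s'\nu-d_\nu\tau .
\]
Here $c$ is computed from $h_s(w)$, so $d$ and $\beta$ are smooth functions of $(\xi_2,f,f')$. They do not vanish, since $d_\nu>0$ when $s=0$. The conditions on the shock front are
\begin{equation}\label{sbc}
\nabla h=\kappa d,\qquad u=u_1-J(w)\nu,\qquad X=\frac{J^2s\kappa}{\rho_1w^2}.
\end{equation}
At $P_1$ and $\ep=0$ we have $\xi=(-M,s)$ and $s^2=1-M^2$. So \eqref{RHd} gives
\begin{equation}\label{sign}
\beta\cdot\xi=d\cdot\xi^\perp=\frac{sJ(1+M^2-wM)}{w(1-M^2)}>0 .
\end{equation}

\begin{lem}\label{equiv}
Let $u,h$ be Lipschitz and $X$ continuous in $\overline{\Omega_f}$, with $q,c>0$ and $h\in C^2(\overline{\Omega_f}\setminus(\overline{\son}\cup S_{R/2}))$. Suppose that each backward streamline of $v$ reaches $\overline{\Gamma_f\cup\son}$ transversally. Assume \eqref{ends} and \eqref{tr}--\eqref{sbc}. Assume also that $(u,h,X)=(u_2,0,0)$ on $\son$ and $|\partial_yu|+|\partial_yh|\le C\sqrt x$. Then \eqref{nc} and \eqref{RH} hold, and $\curl u=\rho X$.
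\end{lem}
\begin{proof}
On $\Gamma_f$ we have $\partial_\tau h=\kappa sh_s'=\partial_\tau h_s(w)$, and $h=h_s(w)=0$ at $P_1$. This gives \eqref{RH}. Set $\mathcal E_1=\dv u+c^{-2}v\cdot\nabla h$ and $\mathcal E_2=\omega-\rho X$.

Along streamlines, $\dot\xi=u-\xi$ and $\dot u=-\nabla h(\xi)$. This system has a $C^1$ right-hand side. Its variational equation gives, along almost every streamline,
\[
v\cdot\nabla(\nabla u)=\nabla u-(\nabla u)^2-\nabla^2h .
\]
The first equation of \eqref{tr} also gives the algebraic identity
\[
q^2\det\nabla u=-|\nabla h|^2-(\dv u)\,v\cdot\nabla h-\omega\,v^\perp\cdot\nabla h .
\]
Taking the trace and the antisymmetric part of the variational equation, we find
\begin{align*}
v\cdot\nabla\mathcal E_1&=\big(1-\dv u+(c^{-2}-2q^{-2})v\cdot\nabla h\big)\mathcal E_1-2q^{-2}(v^\perp\cdot\nabla h)\mathcal E_2-\mathcal N(h),\\
v\cdot\nabla\mathcal E_2&=(1-\dv u)\mathcal E_2-\rho X\mathcal E_1 .
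\end{align*}
Since $\mathcal N(h)=0$ and the coefficients are bounded, it suffices to check the initial values.

On $\Gamma_f$ we have $v=v_\nu\nu-s\tau$, $\partial_\tau u=\kappa(J\tau-sJ'\nu)$ and $v_\nu\partial_\nu u=s\partial_\tau u-\kappa d$. Hence
\begin{align*}
v_\nu\mathcal E_1&=\kappa\big(v_\nu J-s^2J'-s^2v_\nu h_s'/c^2-(1-M_\nu^2)d_\nu\big)=0,\\
\omega&=\kappa s\Big(\frac{J-h_s'}{v_\nu}+J'\Big)=\frac{J^2s\kappa}{wv_\nu}=\rho X .
\end{align*}
Near $\son$ we have $v=\nabla x+O(x)$, so $\partial_xu=-\nabla h+O(x)$. Thus $\dv u=-\partial_xh+O(\sqrt x)$ and $\omega=O(\sqrt x)$, and both $\mathcal E_i$ tend to zero.
\end{proof}

\section{The enthalpy problem in the outer subsonic domain}
\subsection{The problem with frozen coefficients}
Let $\Omega^\sharp$ be the domain obtained from $\Omega_f$ by replacing $\Gamma_f$ with the segment $\xi_1=f_0(\xi_2)-\ep^{1/8}(\ell-\xi_2)$. Given $C_0,N\ge1$, let $\mathcal K$ be the set of $(f,u,h,X)$, with $u,h,X$ defined on $\overline{\Omega^\sharp}$, such that:
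\begin{itemize}
\item[(K1)] \eqref{ends} holds and $\|f''\|_{C^\alpha}\le\ep^{1/8}$;
\item[(K2)] $\|u\|_\infty+\|X\|_{C^\alpha}\le\ep^{1/8}$, $|\nabla u|\le N$, $u=u_2$ on $\son$, and $u\cdot\n=X=0$ on the walls;
\item[(K3)] $0\le-h\le\min\{C_0\ep,\frac{3x}{2(\gamma+1)}\}$, $|\nabla h|\le N$ and $|\partial_yh|\le N\sqrt x$;
\item[(K4)] $K:=h-(\xi-u_2)\cdot(u-u_2)$ satisfies $|K|\le x^{4/3}$.
\end{itemize}
This set is convex and compact in $C^2\times C^0$, and $\Omega_f\subset\Omega^\sharp$. It is not empty: take $f''$ constant, $h=X=0$, and $u$ equal to $u_2$ times a cutoff in $\vartheta$ which vanishes near $\Gamma_0$.

Fix an element of $\mathcal K$ and compute $A,b,H,\beta$ from it. By (K1), $s\ge\xi_2/2$. So $\beta$ points strictly into $\Omega_f$ on $\Gamma_f$, and it is tangential at $P_2$. Let $\chi_N$ be the nearest-point projection onto the closed disc of radius $N$. We seek $Q$, which stands for $-h$, such that
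\begin{equation}\label{Q}
\begin{cases}
A:\nabla^2Q+b\cdot\nabla Q-\chi_N(\nabla Q)\cdot H\nabla Q=0\quad\text{in }\Omega_f,\\
\beta\cdot\nabla Q=0\ \text{ on }\Gamma_f,\qquad \partial_{\n}Q=0\ \text{ on the walls},\\
Q=0\ \text{ on }\son,\qquad Q=\ep g\ \text{ on }S_{R/2},\qquad Q(P_2)=\ep\lambda .
\end{cases}
\end{equation}
We assume that $g,\lambda\ge0$, that $\lambda+\|g\|_{C^{1,\alpha}}\le C_0$, and that $g'=0$ at the ends of $S_{R/2}$. By (K2), reflection across a wall, with $Q$ even and $X$ odd, preserves the equation and the regularity of its coefficients. We therefore treat wall points as interior points. Put
\[
\varpi(x)=\min\{x,\ \ep^{13/12}+\ep x^{1/3}\}.
\]
Splitting at $x=\ep^{13/12}=\eta^2$, we see that
\begin{equation}\label{varpi}
\sup_{0<x<1}\varpi x^{-1/2}+\int_0^1\varpi x^{-3/2}\,dx\le C\eta .
\end{equation}

\begin{thm}\label{outer}
Given $C_0,\Lambda\ge1$, there is $N$ such that, for small $\ep$, problem \eqref{Q} has a unique solution which is continuous in $\overline{\Omega_f}$ and locally $C^{2,\alpha}$ in $\overline{\Omega_f}\setminus(\overline{\son}\cup S_{R/2})$. It satisfies
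\begin{align}
&0\le Q\le\min\Big\{C_0\ep,\ \frac{5x}{4(\gamma+1)},\ C\varpi(x)\Big\},\label{Q0}\\
&|\nabla Q|\le N/\Lambda,\qquad |\partial_yQ|\le N\sqrt x/\Lambda,\label{Q1}\\
&|\partial_x^i\partial_y^kQ|\le C\varpi(x)x^{-i-k/2}\quad(1\le i+k\le2)&&\text{for }|\xi|\ge R,\label{Q2}\\
&|\nabla Q|+(|\xi|-R/2)^{1-\alpha}|\nabla^2Q|\le C\ep&&\text{for }|\xi|\le R.\label{Q3}
\end{align}
\end{thm}

The bound \eqref{Q1} improves the bound (K3) on the coefficients. It rests on the following lemma.

\begin{lem}\label{blow}
For each $\Lambda_1\ge1$ there are $N\ge1$ and $\sigma>0$ with the following property. Let $\mathcal O$ be $B_{1/2}\subset\mathbb R^2$, or its part on one side of a graph $Y_2=\phi(Y_1)$ with $\|\phi'\|_{C^1}\le\sigma$, and let $0\in\overline{\mathcal O}$. Let $F\in C^2(\overline{\mathcal O})$ satisfy
\[
|F|\le\Lambda_1,\qquad |a:\nabla^2F|\le\Lambda_1(1+|\nabla F|^2),
\]
and $\partial_1F+\tilde\beta\,\partial_2F=0$ on the graph, where $\|\tilde\beta\|_{C^1}\le\sigma$. Assume that $|a-a^0|\le\sigma$ for a symmetric matrix $a^0$ with $\Lambda_1^{-1}\le a^0\le\Lambda_1$ and $|\nabla a^0|\le\Lambda_1N$. Then $|\nabla F(0)|\le N/\Lambda_1$.
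\end{lem}
\begin{proof}
In two dimensions, every nonzero real vector defines a first-order boundary condition which satisfies the complementing condition. So the $W^{2,p}$ and Schauder estimates of \cite{ADN} apply whether or not the vector is oblique.

Suppose that there are counterexamples $F_n$ with $N_n\to\infty$ and $\sigma_n\to0$. Let $Y_n$ maximize $(\frac12-|Y|)|\nabla F_n(Y)|$, and put $l_n=|\nabla F_n(Y_n)|\ge N_n/\Lambda_1$. The functions $F_n(Y_n+Y/l_n)$ have gradient of length $1$ at the origin, and of length at most $2$ for $|Y|\le N_n/(4\Lambda_1)$. The rescaled matrices $a^0$ have Lipschitz constant at most $\Lambda_1^2$. By the $W^{2,p}$ estimates, a subsequence converges in $C^1_{\rm loc}$ to a bounded nonconstant function $F$. It satisfies $|a^\infty:\nabla^2F|\le\Lambda_1|\nabla F|^2$ in the plane or in a half-plane, with $\Lambda_1^{-1}\le a^\infty\le\Lambda_1$.

In the second case $F$ is constant on the boundary, and odd reflection reduces it to the first. The functions $e^{\pm\Lambda_1^2F}$ are bounded subsolutions. Apply the weak Harnack inequality \cite[Theorem 9.22]{GT} to their differences from their suprema. It shows that $F$ is close to $\sup F$, and also close to $\inf F$, on most of every large ball. So $F$ is constant, a contradiction.
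\end{proof}

\begin{proof}[Proof of Theorem \ref{outer}]
There are three steps.

\emph{Step 1: Ellipticity and barriers.} Let $\mathbf e=-\nabla x$, $U=(u-u_2)\cdot\mathbf e$ and $V=(u-u_2)\cdot\mathbf e^\perp$. By (K2)--(K4), $|U|\le\bar Cx$ and $V^2\le C\ep^{1/8}x$. Moreover
\begin{equation}\label{ell}
c^2\,\mathbf e\cdot A\mathbf e=c^2-q^2+V^2=2x+(\gamma+1)h-2K-x^2-U^2 .
\end{equation}
Let $x_2=8(\gamma+1)C_0\ep$. We can fix a small $x_0$, independent of $N$, such that for small $\ep$
\[
c^2-q^2\ge x/3\ \text{ in }\Omega^\sharp,\qquad c^2-q^2\ge7x/4\ \text{ for }x_2\le x\le x_0 .
\]
Since $c\le1$, the same lower bounds hold for $\mathbf e\cdot A\mathbf e$. For $x\le x_0$ we may also assume
\[
A:\nabla^2x+b\cdot\nabla x=2(1-x)-\frac1{1-x}+o(1)\le\frac{11}{10},\qquad \mathbf e\cdot H\mathbf e\ge\frac{19}{20}(\gamma+1),
\]
and, by \eqref{sign}, $\beta\cdot\nabla x\le-1/\bar C$ on $\Gamma_f$. Define $\Psi(0)=0$ and
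\[
\Psi'(x)=\min\Big\{\frac5{4(\gamma+1)},\ C_0x_0^{-1/3}\ep x^{-2/3}\max\{1,(x_2/x)^{10/3}\}\Big\}.
\]
The operator in \eqref{Q}, applied to $\Psi(x)$, is at most
\[
(\mathbf e\cdot A\mathbf e)\Psi''+\tfrac{11}{10}\Psi'-\tfrac{19}{20}(\gamma+1)\Psi'^2 .
\]
On three consecutive intervals, $\Psi'$ is constant, a multiple of $x^{-4}$, and a multiple of $x^{-2/3}$. The expression is negative on each, because $\frac{19}{20}\cdot\frac54$, $4\cdot\frac13$ and $\frac23\cdot\frac74$ all exceed $\frac{11}{10}$. Thus $\Psi$ is a strict $C^{1,1}$ supersolution for $x\le x_0$, with $\beta\cdot\nabla\Psi<0$ and $\Psi(x_0)\ge C_0\ep$. The first interval has length comparable to $\ep^{13/12}$, so $\Psi\le C\varpi$.

The matrix $A(P_2)$ is diagonal. Stretch the axes so that it becomes $I$, and use polar coordinates $(r',\vartheta')$ at $P_2$, with $\vartheta'=0$ on $\Gamma_0$. The function $\Psi_2=r'^{1/2}\cos(3\vartheta'/4)$ is comparable to $r'^{1/2}$, and its Laplacian is $-\frac5{16}r'^{-2}\Psi_2$. So it is a strict supersolution near $P_2$ for any drift bounded by $C$. Also $\beta\cdot\nabla\Psi_2<0$ on $\Gamma_f$ near $P_2$, since $\beta(P_2)=-d_\nu\tau$.

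\emph{Step 2: Existence and uniqueness.} Remove $\{x\le\delta'\}$ and $\overline{B_{\delta'}(P_2)}$ from $\Omega_f$, and impose $Q=0$ and $Q=\ep\lambda$ on the respective new arcs. In the remaining domain $A$ is Lipschitz and uniformly elliptic, and $\beta$ is uniformly oblique. Add to $A$ a Lipschitz antisymmetric matrix, supported near the shock, which makes $\beta$ conormal. On the walls $A\n=\n$. We obtain a mixed Dirichlet--conormal problem in divergence form with bounded drift.

If $\chi_N(\nabla Q)$ is frozen, the weak maximum principle and the Fredholm alternative give a unique $H^1$ solution. Schauder's fixed point theorem then gives a solution of the nonlinear problem. It is continuous up to the boundary and classical away from the Dirichlet arcs. The maximum principle and Step 1 give \eqref{Q0} and $|Q-\ep\lambda|\le C\ep|\xi-P_2|^{1/2}$. Letting $\delta'\to0$, we obtain a continuous solution of \eqref{Q}. The difference of two solutions satisfies a homogeneous linear equation with locally bounded drift. It vanishes by the strong maximum principle and Hopf's lemma.

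After reflection across $\Gamma_0$, the point $P_2$ lies on a $C^{2,\alpha}$ boundary on which $\beta$ is $C^{1,\alpha}$ and nonzero. The scaled $W^{2,p}$ estimates bound $\|\nabla^2Q\|_{L^{5/4}}$ by $C\ep r^{1/10}$ on the region $|\xi-P_2|\sim r$. Hence $Q\in W^{2,5/4}$ near $P_2$. The $L^p$ regularity theory for elliptic boundary problems gives $Q\in W^{2,p}$ for every finite $p$. The drift is then $C^\alpha$, and $Q\in C^{2,\alpha}$ near $P_2$ with norm at most $C\ep$. The same estimates give \eqref{Q2} for $x\ge x_1$, for any fixed $x_1>0$. The boundary $C^{1,\alpha}$ estimate \cite[Corollary 8.36]{GT} and the scaled interior Schauder estimate give \eqref{Q3}.

\emph{Step 3: Estimates near the sonic arc.} For $(x_*,y_*)\in\overline{\Omega_f}$ with $0<x_*\le x_1$, let
\[
F(Y)=x_*^{-1}Q(x_*+x_*Y_1,\ y_*+\sqrt{x_*}\,Y_2),\qquad |Y|\le\tfrac12 .
\]
Then $|F|\le1$ and $|a:\nabla^2F|\le\bar C(1+|\nabla F|^2)$, where $a$ is the transformed principal part. By \eqref{ell} and (K3),
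\[
a^0=\operatorname{diag}\Big(\frac{2x+(\gamma+1)h}{x_*},1\Big)
\]
is uniformly elliptic, $|\nabla_Ya^0|\le\bar CN$, and $|a-a^0|\le\bar Cx_*^{1/3}+C\ep^{1/16}$. If the shock meets this region, it is a graph as in Lemma \ref{blow}. By \eqref{sign}, $\|\phi'\|_{C^{1,\alpha}}+\|\tilde\beta\|_{C^{1,\alpha}}\le\bar C\sqrt{x_*}$.

Apply Lemma \ref{blow} with $\Lambda_1=\bar C\Lambda$. This fixes $N$ and $\sigma$; then choose $x_1$, and then $\ep$, small. We get \eqref{Q1} for $x\le x_1$. For $x\ge x_1$ it follows from Step 2.

Finally, $\|a\|_{C^\alpha}\le C$. Indeed, the only term which is not uniformly Lipschitz in $Y$ is $K/x_*$, and
\[
|K(Y)-K(Y')|\le C\min\{x_*^{4/3},\sqrt{x_*}|Y-Y'|\}\le Cx_*^{9/8}|Y-Y'|^{1/4}.
\]
Regard the equation for $F$ as a homogeneous linear equation with bounded drift. The $W^{2,p}$ estimate shows that the drift is bounded in $C^\alpha$. The Schauder estimate then gives $\|F\|_{C^{2,\alpha}(|Y|\le1/4)}\le C\sup F\le C\varpi(x_*)/x_*$. This is \eqref{Q2}.
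\end{proof}

On $\Gamma_f$ we have $-\nabla Q=\hat\kappa d$ for a scalar function $\hat\kappa$. Near $P_1$, $\hat\kappa=-\partial_yQ/(d\cdot(\xi-u_2)^\perp)$, and the denominator stays away from zero by \eqref{sign}. So \eqref{Q2} gives $|\hat\kappa|+x|\partial_\tau\hat\kappa|\le C\varpi x^{-1/2}$. In particular $\|\hat\kappa\|_{C^{1/2}}\le C$. With \eqref{varpi}, \eqref{Q1} and interpolation, we obtain
\begin{equation}\label{kap}
|\hat\kappa|\le\min\{C\eta,\ C\ep x^{-1/2},\ \bar CN\sqrt x/\Lambda\},\qquad \|\hat\kappa\|_{C^\alpha}\le C\eta^{1/2}.
\end{equation}

\subsection{Linearized problem and solvability condition}\label{linear}
Let $\Omega_0=\{|\xi|<1,\ -M<\xi_1<0<\xi_2\}$, $A_0=I-\xi\otimes\xi$ and
\[
\mathcal L_0Q=A_0:\nabla^2Q-2\xi\cdot\nabla Q=(1-|\xi|^2)^{1/2}\dv\big((1-|\xi|^2)^{-1/2}A_0\nabla Q\big).
\]
Lighthill's problem consists of $\mathcal L_0Q=0$, with the conditions of \eqref{Q} on the shock, the walls and the sonic arc, taken at $\ep=0$ and $f\equiv-M$, and with $Q(P_2)=\lambda$. Step 2 above applies, with $Cx^{1/3}$ as the barrier at the arc. Thus there is a unique solution in $\Omega_0$. There is also a unique solution $Q[g,\lambda]$ in $\Omega_0\cap\{|\xi|>R/2\}$ which equals a given continuous function $g$ on $S_{R/2}$.

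The total change of slope of the linearized shock is
\begin{equation}\label{I}
\mathcal I(Q)=-\int_0^\ell\frac{\partial_2Q(-M,\xi_2)}{h_s'(\bar w)\,\xi_2}\,d\xi_2=\frac1{h_s'(\bar w)}\Big(\frac\lambda\ell+\int_0^\ell\frac{\lambda-Q(-M,\xi_2)}{\xi_2^2}\,d\xi_2\Big).
\end{equation}
The integral converges because $Q$ is even in $\xi_2$ and $C^2$ at $P_2$. Write $\mathcal I[g,\lambda]=\mathcal I(Q[g,\lambda])$; this is a bounded linear functional.

If $\lambda>0$ and $Q\le\lambda$, then $\mathcal I(Q)>0$. By the maximum principle, $\mathcal I[0,1]>0$. For the same reason, there is exactly one solution $\bar Q$ in $\Omega_0$ which satisfies the solvability condition
\[
\mathcal I(\bar Q)=k_0 .
\]
Both $\bar\lambda=\bar Q(P_2)$ and $\bar g=\bar Q|_{S_{R/2}}$ are positive.

\begin{lem}\label{limit}
As $\ep\to0$, the solution of \eqref{Q} satisfies $Q/\ep=Q[g,\lambda]+o(1)$ in $C^1$ near $S_R$, and
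\begin{equation}\label{iota}
\iota:=\frac1{f_0'}\int_0^\ell\hat\kappa\,(1+f'^2)^{3/2}\,d\xi_2=\frac{\mathcal I[g,\lambda]}{k_0}+o(1).
\end{equation}
\end{lem}
\begin{proof}
Take any sequence with $\ep\to0$ along which $(g,\lambda)$ converges. The coefficients and the boundaries converge to those of the linear problem. By Theorem \ref{outer} and its proof, a subsequence of $Q/\ep$ converges in $C^1$ up to the boundary away from the sonic arc, and in $C^2$ away from $S_{R/2}$ as well. The quadratic term disappears in the limit. By \eqref{Q0}, the limit lies between $0$ and $Cx^{1/3}$, so it equals $Q[g,\lambda]$. Finally, \eqref{iota} follows from \eqref{kap} by dominated convergence.
\end{proof}

For a function $F$ which is $C^1$ near $S_R$, let $\mathcal RF$ solve $\mathcal L_0\mathcal RF=0$ in $\Omega_0\cap B_R$, with the Neumann condition on the walls and
\begin{equation}\label{robin}
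\big((1-R^2)\partial_r+R^{-1}\big)(\mathcal RF-F)=0\quad\text{on }S_R .
\end{equation}
This Robin problem is coercive. Define
\[
\lambda_0(g)=-\mathcal I[g,0]/\mathcal I[0,1],\qquad \mathcal Sg=\big(\mathcal RQ[g,\lambda_0(g)]\big)\big|_{S_{R/2}} .
\]

\begin{lem}\label{fred}
The operator $I-\mathcal S$ is invertible on $C^0(S_{R/2})$. Its inverse is also bounded on the space of $C^{1,\alpha}$ functions whose derivative vanishes at the ends.
\end{lem}
\begin{proof}
The operator $\mathcal S$ maps $C^0$ boundedly into functions with smooth even extension. So it suffices to prove injectivity. Let $g=\mathcal Sg$ and $Q=Q[g,\lambda_0(g)]$. Then $Q-\mathcal RQ$ vanishes on $S_{R/2}$ and satisfies \eqref{robin}. By the maximum principle it vanishes for $R/2\le|\xi|\le R$. Hence $Q$ extends to a solution in $\Omega_0$, which is a multiple of $\bar Q$. Since $\mathcal I(Q)=0$, we get $Q=0$.
\end{proof}

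\section{The flow near the vertex}
Let $D=\mathcal D\cap B_R$. In this section $u,h,X$ denote functions on $D$.

\subsection{Two linear problems}
\begin{lem}\label{divcurl}
There is an absolute constant $\mu\in(0,\frac12)$ such that the following holds for small $\ep$ and $\frac65\le p\le6$. If $A$ is measurable and $|A-I|\le\mu^2$, then $u\mapsto(A:\nabla u,\curl u)$ is an isomorphism from
\[
\{u\in W^{1,p}(D):\ u\cdot\n=0\text{ on the walls},\ u^\vartheta=0\text{ on }S_R\}
\]
onto $L^p\times L^p$, with uniformly bounded inverse. Moreover, the Neumann problem for the Laplacian in $D$ satisfies the usual $W^{1,4}$ and $W^{2,4}$ estimates.
\end{lem}
\begin{proof}
By scaling we may take $R=1$. If $\ep=0$ and $A=I$, two reflections reduce the statements to the Calder\'on--Zygmund theory in a disc. The curl is odd, so its compatibility condition holds automatically.

The walls have independent normals. Hence Poincar\'e's inequality on the arcs $S_r$ gives $\|u/|\xi|\|_p\le C\|\nabla u\|_p$. Therefore rescaling $\vartheta$ in the components $(u^r,u^\vartheta)$ identifies the space with that for $\ep=0$, and changes $\dv$ and $\curl$ by operators of norm $O(\ep)$. A Neumann series proves the first statement. The same argument, with $u^r=0$ on $S_R$ and divergence of mean zero, gives the $W^{2,4}$ estimate. In the weak form of the Neumann problem the rescaling changes the coefficients by $O(\ep)$ in $L^\infty$. This gives the $W^{1,4}$ estimate.
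\end{proof}

We use the renormalization theorem of DiPerna--Lions \cite{DL}, in the version with boundary traces due to Boyer \cite{Bo}. Let $m\in W^{1,p}(D)$, $p>1$, and suppose that $\dv m$, $X$ and $\dv(mX)$ are bounded. Then $X$ has a bounded trace where $m\cdot\n\ne0$. For every $F\in C^1$,
\begin{equation}\label{ren}
\dv(mF(X))=F(X)\dv m+F'(X)\big(\dv(mX)-X\dv m\big),
\end{equation}
and Green's formula holds with boundary flux $F(X)\,m\cdot\n$.

Let $L\ge\ep^{-2}$, let $T_L$ be the truncation to $[-L,L]$, and put
\[
G(X)=3X-2T_L(X).
\]
Then $G(X)=X$ for $|X|\le L$, and $|X|\le|G(X)|\le3|X|$ for all $X$.

\begin{lem}\label{transport}
Let $\rho\in C(\overline D)$ be positive. Let $m\in W^{1,4}(D)$ satisfy $\dv m=-2\rho$, with $m\cdot\n=0$ on the walls and $m\cdot\n<0$ on $S_R$. If $|X_0|\le L$, the problem
\[
\dv(mX)+\rho G(X)=0\ \text{ in }D,\qquad X=X_0\ \text{ on }S_R
\]
has a unique bounded solution, and $|X|\le2L$. If such data $(\rho,m,X_0)$ converge uniformly to data of the same kind, then $X$ converges in $L^2$.
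\end{lem}
\begin{proof}
Consider $\dv(mX)+3\rho X=\rho F$, that is, $m\cdot\nabla X+\rho X=\rho F$, with $|F|\le2L$. Add $-\delta'\Delta X$ on the left, and impose $\delta'\partial_\n X=(m\cdot\n)(X-X_0)$ on $\partial D$. The maximum principle gives $|X|\le2L$, and a weak limit as $\delta'\to0$ is a solution.

By \eqref{ren}, two bounded solutions with the same $X_0$ satisfy $3\int\rho|X-\tilde X|\le\int\rho|F-\tilde F|$. Also,
\[
4\int_D\rho X^2=2\int_D\rho FX+\int_{S_R}|m\cdot\n|X_0^2 .
\]
Suppose that the data converge, and that $F$ converges in $L^2$. Uniqueness gives weak convergence of $X$, and the last identity makes it strong. Finally, taking $F=2T_L(\tilde X)$ defines a contraction $\tilde X\mapsto X$ in $L^1(\rho\,d\xi)$ with ratio $2/3$. Its fixed point has the stated properties.
\end{proof}

\subsection{A truncated problem}
The data are a Lipschitz function $W$ on $S_R$ which vanishes at the ends, a continuous function $\Phi$ with $|\Phi|\le1$, and a number $B_0$. The unknowns $(u,B)$ determine $h=B-q^2/2$, and then $\rho$, $c$ and $A$. With $P_R=S_R\cap\Gamma_1$, we consider
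\begin{equation}\label{core}
\begin{cases}
\dv(\rho v)+2\rho=0,\qquad \dv(\rho Xv)+\rho G(X)=0,\\
A:\nabla u=0,\qquad \curl u=\rho G(X),\qquad \nabla B=-v-\rho Xv^\perp,\\
u\cdot\n=0\ \text{ on the walls},\qquad B(P_R)=R^2/2+B_0,\\
u^\vartheta=W,\quad \rho Xv\cdot e_r=\Phi\quad\text{on }S_R .
\end{cases}
\end{equation}
These equations imply
\begin{equation}\label{mom}
(v\cdot\nabla)u+\nabla h=\rho(G(X)-X)v^\perp,\qquad v\cdot\nabla B=-q^2 .
\end{equation}
So they reduce to the Euler equations where $|X|\le L$.

For $\sigma\in\{\frac12,1\}$ let $\mathcal G_\sigma$ be the set of $(u,B)\in W^{1,4}(D)$, with $u\cdot\n=0$ on the walls, such that
\begin{gather*}
|u|\le\sigma R/8,\qquad c^2\ge(\sigma L)^{-2},\qquad q\le\sigma\mu c,\qquad h\le\sigma/2\quad\text{in }D,\\
h\ge-\sigma/2\quad\text{for }|\xi|\ge R/2 .
\end{gather*}
The state at rest, $(u,B)=(0,|\xi|^2/2)$, lies in $\mathcal G_{1/2}$. On $\mathcal G_1$ we have $0<\rho\le2$, and $\rho\ge1/2$ for $|\xi|\ge R/2$.

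For $(u,B)\in\mathcal G_1$ we define $(u^*,B^*)=\mathcal M(u,B;W,\Phi,B_0)$ as follows.
\begin{enumerate}
\item Let $k=2\int_D\rho\big/\int_{S_R}\rho|v\cdot e_r|$. Let $m=k\rho v+\nabla\zeta$, where $\partial_\n\zeta=0$ on $\partial D$ and $\dv m=-2\rho$.
\item Let $X$ be given by Lemma \ref{transport} with $X_0=\Phi/(m\cdot\n)$. Here $|X_0|\le C\le L$.
\item Solve $A:\nabla u^*=0$ and $\curl u^*=\rho G(X)$, with the boundary conditions for $u$ in \eqref{core}.
\item Solve $\nabla B^*=\xi-u^*-Xm^\perp$ with $B^*(P_R)=R^2/2+B_0$. The right-hand side is curl-free by (2) and (3).
\end{enumerate}

\begin{lem}\label{M}
The $W^{1,4}$ norm of $(u^*,B^*)$ is bounded in terms of $L$ and the data only. On sets where $\|(u,B)\|_{W^{1,4}}$ and $\|W\|_{C^{0,1}}$ are bounded, $\mathcal M$ is continuous for uniform convergence. For zero data its value is the state at rest. Every fixed point solves \eqref{core}, with $|X|\le2L$.
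\end{lem}
\begin{proof}
Lemma \ref{divcurl} gives $m\in W^{1,4}$ and $\|m\|_{L^4}\le C$. The first three statements follow from Lemmas \ref{divcurl} and \ref{transport} by compactness and uniqueness.

At a fixed point, $v\cdot\nabla h=-v\otimes v:\nabla u-Xv\cdot\nabla^\perp\zeta$. Since $A:\nabla u=0$, this gives $\dv(\rho v)+2\rho=-\rho c^{-2}Xv\cdot\nabla^\perp\zeta$. Hence
\[
\Delta\zeta-k\rho c^{-2}Xv\cdot\nabla^\perp\zeta=2(k-1)\rho,\qquad \partial_\n\zeta=0 .
\]
The drift is bounded and the right-hand side has one sign. By the strong maximum principle, $\zeta$ is constant and $k=1$. Thus $m=\rho v$.
\end{proof}

\subsection{A priori estimates}
The next theorem is the key estimate. Its constants do not depend on $L$.

\begin{thm}\label{inner}
Let $(u,B)\in\mathcal G_1$ and $|X|\le2L$ solve \eqref{core}, with
$\|W\|_{C^{0,1}}+\|\Phi\|_\infty+|B_0|\le C\eta$. If $\ep$ is small, then $(u,B)\in\mathcal G_{1/2}$ and
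\begin{gather}
\int_{\{|X|>t\}}\rho\le C\eta^2t^{-2}\quad(t>0),\qquad \|(u,h)\|_{W^{1,p}(D)}\le C_p\eta\quad(p<2),\label{weak}\\
\|X\|_{L^\infty(D\setminus B_{R/3})}+\|(u,h)\|_{W^{1,4}(D\setminus B_{R/3})}\le C\eta,\qquad \|u\|_{L^\infty(D)}\le C\eta^{1/2}.\label{ann}
\end{gather}
\end{thm}

\begin{proof}
There are four steps.

\emph{Step 1: Integral estimates.} On $S_R$ we have $|X|\le C\eta$. By \eqref{ren},
\begin{equation}\label{F}
\dv(\rho vF(X))=\rho\big((2T_L(X)-X)F'(X)-2F(X)\big),\qquad |2T_L(X)-X|\le|X| .
\end{equation}
Take $F=X^2$ for $|X|\le t$ and $F=2t|X|-t^2$ otherwise, and integrate. This gives
\[
2t\int_D\rho(|X|-t)_+\le\int_{S_R}\rho|v\cdot e_r|X^2\le C\eta^2,
\]
which is the first bound in \eqref{weak}. Hence $\|\rho X\|_{L^p}\le C_p\eta$ for $p<2$. The second bound follows from Lemma \ref{divcurl} and the identities
\[
\nabla(B-|\xi|^2/2)=-u-\rho Xv^\perp,\qquad h=(B-|\xi|^2/2)+\xi\cdot u-|u|^2/2 .
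\]

Let $\phi=(|\xi|-R/4)_+^8$. Since $|u|\le R/8$, we have $v\cdot\nabla\phi\le-\phi$. So \eqref{F} gives $\dv(\rho v|\phi X|^n)\le-2\rho|\phi X|^n$. Integrating and letting $n\to\infty$, we get $|\phi X|\le C\eta$. Now apply Lemma \ref{divcurl}, with $p=4$, to a cutoff of $u$. This proves the first part of \eqref{ann}. In particular, the inequalities defining $\mathcal G_{1/2}$ hold for $|\xi|\ge R/2$.

By \eqref{mom}, $\dv(\rho v(B-t)_+)\le-2\rho(B-t)_+$ for every $t$. Integration gives a maximum principle: on the intersection of $D$ with a disc, $B$ is bounded by its maximum over the part of the boundary which is not on the walls. In particular $h\le B\le R^2/2+C\eta\le1/4$.

\emph{Step 2: The sound speed decays slowly with the scale.} Let
\[
a=(1+(\gamma-1)B)^{1/2}=(c^2+(\gamma-1)q^2/2)^{1/2}.
\]
It obeys the same maximum principle. Since $\rho=c^2\rho^{2-\gamma}$ and $\gamma\le2$,
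\begin{equation}\label{a}
c\le a\le2c,\qquad \rho\le2a^2,\qquad |\nabla a|\le1+\rho|X| .
\end{equation}
Fix $\xi_0\in\overline D$ with $|\xi_0|\le R/2$, and let $\delta=\eta^{1/2}$. For $r\le\delta$, the set $D_r=D\cap B_r(\xi_0)$ is convex and contains a quarter disc of radius $r$. Write $\av{\cdot}_r$ for the mean over $D_r$, and put
\begin{gather*}
a_r=\sup_{D_r}a,\qquad E(r)=r^{-1/2}\|\nabla u\|_{L^{4/3}(D_r)},\\
I(r)=\int_{D_r}\rho|X|^{4/3},\qquad e(r)=r^{-1/2}I(r)^{3/4}.
\end{gather*}
The mass of $D_r$ is at most $Ca_r^2r^2$. So \eqref{weak} gives $I(r)\le C\eta^{4/3}(a_rr)^{2/3}$, and
\begin{equation}\label{e}
r^{-1/2}\|\rho X\|_{L^{4/3}(D_r)}\le Ca_r^{1/2}e(r)\le C\eta a_r .
\end{equation}
The Sobolev--Poincar\'e inequality gives, for $0<\theta<1$,
\begin{equation}\label{osc}
\begin{gathered}
\|v-\av v_r\|_{L^4(D_r)}\le Cr^{1/2}(r+E(r)),\\
|\av v_{\theta r}-\av v_r|+|\av a_{\theta r}-\av a_r|\le C_\theta\big(r+E(r)+a_r^{1/2}e(r)\big).
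\end{gathered}
\end{equation}

We claim that, for $\theta\le1/4$ and with $C$ independent of $\theta$,
\begin{equation}\label{E}
E(\theta r)\le C\theta^{1/2}E(r)+C\theta^{-1/2}a_r^{1/2}e(r).
\end{equation}
Choose a constant vector $\bar u$, tangent to each wall which meets $B_{r/2}(\xi_0)$, such that $\|u-\bar u\|_{L^4(D_r)}\le Cr^{1/2}E(r)$. This is possible by the slip condition and the trace inequality. Let $\chi$ be a cutoff supported in $B_{r/2}(\xi_0)$ and equal to $1$ on $B_{r/4}(\xi_0)$. By Lemma \ref{divcurl}, $\chi(u-\bar u)=V_1+V_2$, where $V_1$ is produced by $\chi\curl u$ and $V_2$ by the terms containing $\nabla\chi$. Then $\|\nabla V_1\|_{4/3}\le C\|\rho X\|_{L^{4/3}(D_r)}$ and $\|\nabla V_2\|_4\le Cr^{-1/2}E(r)$. H\"older's inequality on $D_{\theta r}$ gives \eqref{E}.

Next, extend $a-\av a_r$ to $B_r(\xi_0)$ with control of its scaled $W^{1,1}$ norm. By Fubini's theorem there is a circle, of radius between $r/2$ and $r$, on which it is bounded by $Cr^{-1}\|\nabla a\|_{L^1(D_r)}$. The maximum principle, \eqref{a} and \eqref{e} give
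\begin{equation}\label{sup}
a_{r/2}\le\av a_r+C(r+\eta a_r).
\end{equation}
Call the radii $2^{-i}\delta$, $i\ge0$, dyadic. We prove by induction that
\begin{equation}\label{slow}
a_{r/2}\ge2^{-1/8}a_r\qquad\text{for all dyadic }r .
\end{equation}
Step 1 gives $a_\delta^2\le1+R^2/2+C\eta$. The $L^6$ bound for $B-|\xi|^2/2$ gives $a_{\delta/2}^2\ge1-C\eta\delta^{-1/3}$. So \eqref{slow} holds for $r=\delta$. If it holds down to $r$, then $a_r\ge\frac12(r/\delta)^{1/8}\ge r/(2\delta)$. By \eqref{e}, \eqref{osc} and \eqref{sup},
\[
a_{r/4}\ge\av a_{r/4}\ge a_{r/2}-C\delta a_r\ge2^{-1/8}a_{r/2},
\]
which completes the induction.

Choose a power of two $\theta$ so small that $C\theta^{3/8}\le\frac12$ in \eqref{E}. Then $E(\theta r)/a_{\theta r}\le\frac12E(r)/a_r+C\eta$. Also $E(\delta)\le C\eta\delta^{-1/2}\le\delta$. Thus, for all dyadic $r$,
\begin{equation}\label{all}
r\le2\delta a_r,\qquad E(r)+a_r^{1/2}e(r)\le C\delta a_r,\qquad \av a_r\ge\tfrac34a_r\ge\tfrac14r^{1/8}.
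\end{equation}

\emph{Step 3: Decay when the mean flow is not small.} Let $\Lambda_2\ge4$ be a constant to be chosen. Suppose that a dyadic radius $r_*$ satisfies
\begin{equation}\label{stop}
|\av v_{r_*}|\ge\Lambda_2\delta a_*,\qquad a_*:=a_{r_*}.
\end{equation}
Put $\tilde e(r)=a_*^{1/2}e(r)$. Consider $r\le r_*$ such that $\bar v=\av v_r$ satisfies $|\bar v|\ge2\delta a_*$. Then $|\bar v|\ge r$.

By \eqref{F}, $|\dv(\rho v|X|^{4/3})|\le4\rho|X|^{4/3}$. We test this with
\[
\varphi=\chi\;T_{\theta r}\big((\xi-\xi_0)\cdot\bar v/|\bar v|\big),
\]
where $\chi\ge0$ is the cutoff above and $\theta\le1/4$. There is no flux through the walls. We have $|\varphi|\le\theta r$, $|\nabla\varphi|\le C$ and $\bar v\cdot\nabla\varphi\ge|\bar v|(\mathbf 1_{D_{\theta r}}-C\theta)$. Therefore
\begin{equation}\label{sweep}
I(\theta r)\le C\theta I(r)+\frac C{|\bar v|}\int_{D_r}\rho\,|v-\bar v|\,|X|^{4/3}.
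\end{equation}
By \eqref{weak}, $\int_{D_r}\rho|X|^{16/9}\le t^{4/9}I(r)+C\eta^2t^{-2/9}$ for every $t>0$. Optimizing in $t$ gives the bound $C\eta^{4/3}I(r)^{1/3}$. By H\"older's inequality and \eqref{osc}, the integral in \eqref{sweep} is at most
\[
\Big(\int_{D_r}\rho|v-\bar v|^4\Big)^{1/4}\Big(\int_{D_r}\rho|X|^{16/9}\Big)^{3/4}\le Ca_*^{1/2}r^{1/2}(r+E(r))\,\eta\,I(r)^{1/4}.
\]
Since $I(r)=(r/a_*)^{2/3}\tilde e(r)^{4/3}$, we obtain
\[
\theta^{2/3}\tilde e(\theta r)^{4/3}\le C\theta\,\tilde e(r)^{4/3}+C\frac{\eta a_*}{|\bar v|}(r+E(r))\,\tilde e(r)^{1/3}.
\]
Here $\eta a_*/|\bar v|\le\delta$, and both sides are homogeneous of degree $4/3$. Hence
\begin{equation}\label{decay}
\tilde e(\theta r)\le C\theta^{1/4}\tilde e(r)+C_\theta\delta^{3/4}\big(r+E(r)+\tilde e(r)\big).
\end{equation}

Let $Y(r)=r+E(r)+\theta^{-1}\tilde e(r)$. Fix $\theta$ small, and then take $\ep$ small. By \eqref{E} and \eqref{decay}, $Y(\theta r)\le Y(r)/2$. By \eqref{all}, $Y(r_*)\le C\delta a_*$. We iterate along the radii $\theta^ir_*$. As long as the iteration applies, \eqref{osc} bounds the total change of $\av v$ and of $\av a$ by $C_2\delta a_*$, where $C_2$ does not depend on $\Lambda_2$. Choose $\Lambda_2=C_2+4$. Then the condition $|\bar v|\ge2\delta a_*$ persists for all $i$. Since $v$ and $a$ are continuous,
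\begin{equation}\label{point}
|v(\xi_0)-\av v_{r_*}|\le C_2\delta a_*,\qquad a(\xi_0)\ge a_*/2 .
\end{equation}

\emph{Step 4: Pointwise bounds.} By \eqref{weak}, $|\av v_\delta+\xi_0|\le C\delta$. There are two cases.

If \eqref{stop} holds for $r_*=\delta$, then \eqref{point} gives $|u(\xi_0)|\le C\delta$ and $c(\xi_0)\ge1/8$. Hence $q/c\le4R+C\delta\le\mu/2$ at $\xi_0$.

Otherwise $|\xi_0|\le C\delta$, and we claim that $q(\xi_0)\le C\delta a(\xi_0)$. If \eqref{stop} fails for all dyadic radii, this follows by continuity. If not, let $r_*$ be the largest one for which it holds. Then \eqref{stop} fails at $2r_*$, so \eqref{osc}, \eqref{slow} and \eqref{all} give $|\av v_{r_*}|\le C\delta a_*$. The claim follows from \eqref{point}. So in this case too, $|u(\xi_0)|\le C\delta$ and $q/c\le\mu/2$.

Finally, $|\nabla a|\le5L$. Use \eqref{all} at a dyadic radius in $[L^{-2}/2,L^{-2}]$. It gives $a(\xi_0)\ge\frac18L^{-1/4}-5/L\ge4/L$, so $c(\xi_0)\ge2/L$. Thus $(u,B)\in\mathcal G_{1/2}$.
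\end{proof}

\section{Nonlinear free boundary problem}
From now on, the unknowns of Section 5 carry a hat.

\subsection{Nonlinear iteration scheme}
Let
\[
\mathcal C=\{g:\ \|g-\bar g\|_{C^{1,\alpha}(S_{R/2})}\le\delta_2,\ g'=0\text{ at the ends}\},\qquad \mathcal J=[\bar\lambda-\delta_1,\bar\lambda+\delta_1].
\]
Choose $\delta_1$, and then $\delta_2$, so small that on $\mathcal C\times\mathcal J$
\[
g>0,\qquad\lambda>0,\qquad \mathcal I[g,\lambda]\ge k_0/2,\qquad |\lambda_0(g-\bar g)|\le\delta_1/2 .
\]
Fix $C_0\ge1$ with $\lambda+\|g\|_{C^{1,\alpha}}\le C_0$ on this set.

Given $(f,u,h,X)\in\mathcal K$ and $(g,\lambda)\in\mathcal C\times\mathcal J$, let $Q$, $\hat\kappa$ and $\iota$ be as in Section 4. Define
\begin{gather*}
h^*=-Q,\qquad \lambda^*=\lambda+k_0(1-\iota)/\mathcal I[0,1],\\
(f^*)''=\iota^{-1}\hat\kappa\,(1+f'^2)^{3/2},\qquad f^*(\ell)=f_0(\ell),\qquad (f^*)'(\ell)=f_0' .
\end{gather*}
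By the definition of $\iota$, $(f^*)'(0)=0$. With the old field $v=u-\xi$, solve
\[
(v\cdot\nabla)u^*=\nabla Q,\qquad v\cdot\nabla X^*=X^*\qquad\text{in }\Omega_f .
\]
On $\son$ the data are $(u_2,0)$. At $(f(\xi_2),\xi_2)\in\Gamma_f$ they are $X^*=J^2s\hat\kappa/(\rho_1w^2)$, computed from $f$, and $u^*=u_1-J(w)\nu$, computed from $f^*$ at the same $\xi_2$. Extend $u^*,h^*,X^*$ to $\Omega^\sharp$, constant on horizontal segments to the left of $\Gamma_f$.

\begin{lem}\label{self}
If $\Lambda$ is large and $\ep$ is small, then $(f^*,u^*,h^*,X^*)\in\mathcal K$ and $\lambda^*\in\mathcal J$, and they depend continuously on the given elements. Moreover,
\begin{equation}\label{new}
|u^*|+|X^*|\le C\eta,\qquad |\partial_yu^*|\le C\min\{\eta,\sqrt x\},\qquad |\nabla u^*|\le C\eta\ \text{ for }|\xi|\le2R .
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{limit}, $\iota\ge1/3$ and $\lambda^*=\bar\lambda+\lambda_0(g-\bar g)+o(1)\in\mathcal J$. By \eqref{kap}, $\|(f^*)''\|_{C^\alpha}\le C\eta^{1/2}$, which gives (K1).

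We have $v\cdot\nabla x\ge R/4$. The field $v$ is tangent to the walls, enters transversally through $\Gamma_f\cup\son$, and leaves through $S_{R/2}$. The inflow boundary is a Lipschitz graph $x=x_{\rm in}(y_0)$. So the streamlines are graphs $y=y(x;y_0)$, and $(x,y_0)$ are bi-Lipschitz coordinates with constants $C$. Along a streamline,
\[
u^*=u^*_{\rm in}(y_0)+\int_{x_{\rm in}(y_0)}^x\frac{\nabla Q}{v\cdot\nabla x}\,dx',\qquad X^*=X^*_{\rm in}(y_0)\exp\int_{x_{\rm in}(y_0)}^x\frac{dx'}{v\cdot\nabla x}.
\]
The data are continuous at $P_1$. By \eqref{kap}, $|X^*|\le C\eta$ and $\|X^*\|_{C^\alpha}\le C\eta^{1/2}$.

Differentiate the first formula in $y_0$. The data and the lower limit contribute $O(|\hat\kappa|)$ for a streamline from the shock, and nothing for one from the arc. By \eqref{Q2} and \eqref{Q3}, the derivative of the integrand is at most
\[
C\varpi x^{-3/2}+C\ep(|\xi|-R/2)^{\alpha-1}.
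\]
The last term is integrable, since the streamlines cross $S_{R/2}$ transversally. With \eqref{varpi}, this gives \eqref{new} and $|\nabla u^*|\le\bar C|\nabla Q|+C\eta\le\bar CN/\Lambda+C\eta$. On the walls, $u^*\cdot\n$ and $X^*$ vanish initially, and they remain zero because $\partial_\n Q=0$. This proves (K2) in $\Omega_f$ for large $\Lambda$. Condition (K3) in $\Omega_f$ follows from \eqref{Q0} and \eqref{Q1}.

For (K4), note that
\[
v\cdot\nabla K^*=(u-u_2)\cdot\nabla h^*-v\cdot(u^*-u_2)=O(x).
\]
Integrating \eqref{kap} from $P_1$ gives $|h^*|+|u^*-u_2|\le Cx^{3/2}$ on $\Gamma_f$. Hence $|K^*|\le C\min\{x^{3/2},\eta\}\le C\eta^{1/9}x^{4/3}$.

A point of $\Omega^\sharp\setminus\Omega_f$ is at horizontal distance at most $\bar C\ep^{1/8}x$ from $\Gamma_f$. The gradients of the extended $u^*$ and $h^*$ are bounded there by $\bar C|\hat\kappa|$. By \eqref{Q0} and \eqref{kap}, conditions (K2)--(K4) therefore hold in $\Omega^\sharp$, once $\Lambda$ exceeds a constant $\bar C$. Continuity follows from the uniform estimates and the uniqueness of solutions of \eqref{Q} and of the transport equations.
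\end{proof}

We now add the inner unknowns. An element of $\mathcal K$ defines the data
\begin{equation}\label{data}
W=u^\vartheta|_{S_R},\qquad \Phi=\rho Xv\cdot e_r|_{S_R},\qquad B_0=B(P_R)-R^2/2 .
\end{equation}
Let $\mathcal B$ be a closed ball in the space of $(\hat u,\hat B)\in W^{1,4}(D)$ with $\hat u\cdot\n=0$ on the walls. We take it so large that it contains all values of $\mathcal M$ for the data \eqref{data} multiplied by numbers in $[0,1]$. It is convex and compact in $C^0$. In this topology $\mathcal B\cap\mathcal G_{1/2}$ is closed and lies in the relative interior of $\mathcal B\cap\mathcal G_1$. So there is a continuous $\psi:\mathcal B\to[0,1]$ which equals $1$ on $\mathcal G_{1/2}$ and $0$ outside $\mathcal G_1$. Define
\[
(\hat u^*,\hat B^*)=\mathcal M(\hat u,\hat B;\psi W,\psi\Phi,\psi B_0)\quad\text{if }(\hat u,\hat B)\in\mathcal G_1,
\]
and let it be the state at rest otherwise. Finally, let $\Pi$ be the nearest-point projection onto $\mathcal C$ in $L^2$, and put
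\begin{equation}\label{g}
g^*=\Pi\Big(g-(I-\mathcal S)^{-1}\big(g+\ep^{-1}\hat h|_{S_{R/2}}\big)\Big),\qquad \hat h=\hat B-|\hat u-\xi|^2/2 .
\end{equation}

By Lemmas \ref{fred}, \ref{M} and \ref{self}, we have defined a continuous map of the compact convex set $\mathcal K\times\mathcal C\times\mathcal J\times\mathcal B$ into itself. By Schauder's theorem it has a fixed point for each $L\ge\ep^{-2}$.

At a fixed point, $\lambda^*=\lambda$ gives $\iota=1$, and so $\hat\kappa=\kappa$. By \eqref{Q1} the cutoff $\chi_N$ is inactive. Lemma \ref{equiv} shows that $(u,h)$ solves the Euler equations in $\Omega_f$, with the required conditions on $\Gamma_f$, $\son$ and the walls.

By \eqref{new}, the data \eqref{data} have size $C\eta$. The pair $(\hat u,\hat B)$ lies in $\mathcal G_1$, since otherwise it would equal the state at rest. By Lemma \ref{M} and Theorem \ref{inner} it lies in $\mathcal G_{1/2}$. Thus $\psi=1$, and it solves \eqref{core} with the data \eqref{data}. Both $B$ and $\hat B$ have tangential derivative $-W-\Phi$ on $S_R$. Therefore
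\begin{equation}\label{match}
\hat u^\vartheta=u^\vartheta,\qquad \hat B=B\qquad\text{on }S_R .
\end{equation}

\subsection{Matching of the two solutions}
We need an identity for $W^{1,4}$ solutions of \eqref{nc} with $q>0$. Let $\Theta$ be the angle of $v$. Writing \eqref{nc} in the frame $(v,v^\perp)$ gives
\begin{equation}\label{angle}
-\nabla^\perp\Theta=\frac{A\nabla h-v}{q^2},\qquad \dv\frac v{q^2}=\Big(2-\frac{q^2}{c^2}\Big)\frac{v\cdot\nabla h}{q^4}.
\end{equation}
Thus $h$ solves a divergence-form equation whose coefficients do not contain the vorticity. This applies to $(u,h)$. By \eqref{ann}, it also applies to $(\hat u,\hat h)$ for $|\xi|>R/3$.

\begin{lem}\label{dir}
At a fixed point, $\hat h=h$ on $S_{R/2}$. Moreover $(g,\lambda)=(\bar g,\bar\lambda)+o(1)$, and $\hat h/\ep=-\bar Q+o(1)$ in $L^2(D)$.
\end{lem}
\begin{proof}
For any pair $(u,h)$, put $F=\nabla h-(\xi\cdot\nabla)u$ and $F_0=\dv u-\xi\cdot\nabla h$. Then, identically,
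\begin{equation}\label{id}
A_0\nabla h=\nabla^\perp(|\xi|u^\vartheta)-u+F+\xi F_0 .
\end{equation}
For the inner solution, \eqref{core} and \eqref{mom} give
\[
\hat F=-(\hat u\cdot\nabla)\hat u+\hat\rho(G(\hat X)-\hat X)\hat v^\perp,\qquad \hat F_0=-\Big(\hat u+\frac{1-\hat c^2}{\hat c^2}\hat v\Big)\cdot\nabla\hat h .
\]
Since $|\nabla\hat h|\le C\hat q|\nabla\hat u|$ and $\hat q\le\hat c$, we have $|\hat F_0|\le C(|\hat u|+|\hat h|)|\nabla\hat u|$. By \eqref{weak}, the truncation term in $\hat F$ has $L^{6/5}$ norm at most $C\eta^{5/3}L^{-2/3}$. Using $W^{1,3/2}\subset L^6$, we get $\|(\hat F,\hat F_0)\|_{L^{6/5}}\le C\eta^2$. Testing \eqref{id} with $\nabla\varphi$ gives
\[
\int_D\big(A_0\nabla\hat h\cdot\nabla\varphi-\varphi\,\xi\cdot\nabla\hat h\big)+\int_{S_R}(\partial_\vartheta\hat u^\vartheta+\hat u^r)\varphi=\int_D\big((\hat F+\xi\hat F_0)\cdot\nabla\varphi+\hat F_0\varphi\big).
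\]

For the outer solution, $F$ and $F_0$ are $O(\eta^2)$ near $S_R$. So the radial component of \eqref{id} reads $\partial_\vartheta u^\vartheta+u^r=-(1-R^2)\partial_rh+O(\eta^2)$ on $S_R$. By \eqref{match} and \eqref{ann}, $R(\hat u^r-u^r)=\hat h-h+O(\eta^2)$ there. Hence
\[
\partial_\vartheta\hat u^\vartheta+\hat u^r=R^{-1}\hat h-\big((1-R^2)\partial_r+R^{-1}\big)h+O(\eta^2).
\]
Thus $\hat h$ solves the weak form of the Robin problem for $\mathcal Rh$, up to errors $O(\eta^2)$. Rescaling the angle adds an error $O(\ep\eta)$. After reflection, the $W^{1,6/5}$ estimate in the disc gives
\[
\|\hat h-\mathcal Rh\|_{W^{1,6/5}(D)}\le C\eta^2=o(\ep).
\]

Since $\iota=1$, Lemma \ref{limit} gives $\lambda=\bar\lambda+\lambda_0(g-\bar g)+o(1)$. Since $\mathcal R\bar Q=\bar Q$, it follows that
\begin{equation}\label{exp}
-\hat h/\ep=\bar Q+\mathcal RQ[g-\bar g,\lambda_0(g-\bar g)]+o(1)\quad\text{in }L^2(D).
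\end{equation}
By \eqref{ann} and \eqref{angle}, $\hat h$ solves near $S_{R/2}$ a homogeneous equation with $C^{1/2}$ leading coefficients and bounded drift. After reflection, \cite[Theorem 8.32]{GT} bounds $\hat h/\ep$ in $C^{1,1/2}$ there. So \eqref{exp} holds in $C^{1,\alpha}(S_{R/2})$, that is,
\[
g+\hat h/\ep=(I-\mathcal S)(g-\bar g)+o(1).
\]
The argument of $\Pi$ in \eqref{g} is therefore $\bar g+o(1)$, and it belongs to $\mathcal C$. So the projection is inactive. Then $g=g^*$ gives $g=\bar g+o(1)$ and $\hat h=-\ep g=h$ on $S_{R/2}$.
\end{proof}

\begin{lem}\label{glue}
At a fixed point, $(\hat u,\hat h)=(u,h)$ in $\mathcal A=D\setminus\overline{B_{R/2}}$.
\end{lem}
\begin{proof}
Let $Z=\hat h-h$ and $\mathbf w=\hat u-u$. Then $Z=0$ on $S_{R/2}$. In $\mathcal A$, both solutions are $O(\eta)$, and $|\nabla u|+|\nabla h|\le C\eta$. Multiply
\[
(\hat v\cdot\nabla)\mathbf w=-\nabla Z-(\mathbf w\cdot\nabla)u
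\]
by $\hat\rho\,\mathbf w$ and integrate, using $\dv(\hat\rho\hat v)=-2\hat\rho$. The flux through $S_{R/2}$ has the good sign. On $S_R$, \eqref{match} gives $|\mathbf w|\le C|Z|$. Hence
\begin{equation}\label{w}
\|\mathbf w\|_{L^2(\mathcal A)}\le C\|\nabla Z\|_{L^2(\mathcal A)}.
\end{equation}

Let $\varphi=|\xi|^2(1-|\xi|^2)^{-1/2}Z$. By \eqref{angle}, each solution satisfies
\[
\int_{\mathcal A}\Big(\frac{A\nabla h\cdot\nabla\varphi}{q^2}+\Big(2-\frac{q^2}{c^2}\Big)\frac{v\cdot\nabla h}{q^4}\varphi\Big)-\int_{S_R}\frac{v\cdot e_r}{q^2}\varphi=-\int_{\mathcal A}\nabla^\perp\Theta\cdot\nabla\varphi .
\]
We subtract the two identities and estimate the three terms.

With the coefficients of the state at rest, the first term gives exactly
\[
\int_{\mathcal A}(1-|\xi|^2)^{-1/2}A_0\nabla Z\cdot\nabla Z .
\]
By \eqref{w}, the error made by using these coefficients is $O(\eta)\|\nabla Z\|_2^2$.

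On $S_R$ we have $q^2=2(B-h)$, $v\cdot e_r=-(q^2-(u^\vartheta)^2)^{1/2}$ and $\Theta=\vartheta+\pi-\arcsin(u^\vartheta/q)$, where $B$ and $u^\vartheta$ are common to both solutions. So the second term gives $\int_{S_R}(R^{-3}+O(\eta))Z\varphi\ge0$.

Likewise $\hat\Theta-\Theta=kZ$ on $S_R$, where $k$ is $u^\vartheta$ times a smooth function of $(u^\vartheta,B,h,\hat h)$. The same formula defines $k$ in $\mathcal A$, with $\|k\|_{W^{1,4}}\le C\eta$ and $k=0$ on the walls. The function $\hat\Theta-\Theta-kZ$ vanishes on $S_R$ and the walls, and $\varphi$ vanishes on $S_{R/2}$. So the third term equals $-\int\nabla^\perp(kZ)\cdot\nabla\varphi=O(\eta)\|\nabla Z\|_2^2$.

Altogether $\|\nabla Z\|_2^2\le C\eta\|\nabla Z\|_2^2$. Hence $Z=0$, and $\mathbf w=0$ by \eqref{w}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small $\ep$. By Lemma \ref{glue}, for each $L\ge\ep^{-2}$ the two solutions define one flow $(\rho_L,u_L;f_L)$. Let $L\to\infty$ along a subsequence. The outer parts and $(g,\lambda)$ converge. By the continuity in Lemma \ref{self}, the limit again satisfies the hypotheses of Lemma \ref{equiv}. So it is a Lipschitz solution in $\Omega_f$, with all the required boundary conditions and with $c^2-q^2\ge x/3$.

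In $D$, $(u_L,h_L)$ is bounded in $W^{1,p}$ for every $p<2$. The same holds for $\rho_L$, which is a Lipschitz function of $h_L\le1/2$, and for $a_L$, by \eqref{a}. Moreover $\rho_L$ and $u_L$ are uniformly bounded. So we may assume weak convergence in $W^{1,p}$ and convergence almost everywhere. By \eqref{weak},
\[
\|\rho_L(G(X_L)-X_L)\|_{L^1(D)}\le C\eta^2/L\to0 .
\]
Hence \eqref{core} and \eqref{mom} show that the limit solves \eqref{ss} in $D$, with the slip condition. It also satisfies $\nabla B=-v-\omega v^\perp$ and $q\le\mu c/2$. It agrees with the outer solution in $\mathcal A$.

The bound $\av a_r\ge r^{1/8}/4$ in \eqref{all} passes to the limit. On the other hand, a Sobolev function has $\av{|a|}_r=o(r)$ at almost every point of its zero set. So $c\ge a/2>0$ almost everywhere. This gives $\rho>0$ almost everywhere for $\gamma>1$; for $\gamma=1$ we use $\rho=e^h$. Thus the limit is a solution in the sense of Definition \ref{def}, and (1) holds.

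By \eqref{weak}, $\int_{\mathcal O}|\omega|\le C\eta|\mathcal O|^{1/2}$ for each measurable $\mathcal O\subset D$, which is the $L^{2,\infty}$ bound in $D$. The rest of (2), and (4), follow from \eqref{Q0}, \eqref{kap}, \eqref{ann}, \eqref{new} and Lemmas \ref{limit} and \ref{dir}.

Finally, suppose that $X=\omega/\rho$ is bounded. Taking the curl of $\nabla B=-v-\omega v^\perp$ gives $\dv(\rho Xv)+\rho X=0$. By \eqref{ren}, $\dv(\rho X^2v)=0$ in $D$. Integrating, we get $X=0$ on $S_R$. Every streamline from $\Gamma_f$ crosses $S_R$, so \eqref{sbc} gives $\kappa\equiv0$. This contradicts $f'(0)=0<f'(\ell)$, and (3) follows.
\end{proof}

\end{document}
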